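\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Lam}{\Lambda}
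\newcommand{\lam}{\lambda}
\newcommand{\gam}{\gamma}
\newcommand{\bd}{\mathbf{d}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ic}{ic}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Basic functions of spherical varieties]{Basic functions of singular spherical varieties and local $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a finite field and let $X$ be an affine spherical variety for a split reductive group $G$ over $k$. The intersection complex of the arc space of $X$ gives a function $\Phi_X$ on the $k((t))$-points of the open orbit. Sakellaridis conjectured that $\Phi_X$ is the generating function of a local $L$-factor of the dual group of $X$. We prove this in large characteristic whenever the open Borel orbit has connected stabilizers and the open $G$-orbit carries a semi-invariant volume form. No assumption is made on the singularities of $X$ or on the size of its dual group.

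The formula has two parts. One is the function of Braverman and Kazhdan, built from a principal nilpotent element of a Levi subalgebra of $\fg^\vee$. The other is the value at $1/2$ of the $L$-factor of a representation determined by the colors and the boundary of $X$. When the dual group of $X$ is all of $G^\vee$, this gives the character identity conjectured by Sakellaridis and Wang.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notation}
Let $k$ be a field with $q$ elements, $\cO=k[[t]]$ and $F=k((t))$. Let $G$ be a split connected reductive group with simply connected derived group. We fix a Borel subgroup $B$ and a maximal torus $T\subset B$, with Weyl group $W$ and cocharacter lattice $\Lam_T$. Put $K=G(\cO)$. Groups act on varieties on the right. We identify $\Ql$ with $\CC$.

The character of a representation $V$ of a complex torus is written $[V]=\sum\dim V_\lam\, e^\lam$. If $a=\sum n_xx$ is an integral combination of monomials $x=q^{r}e^\lam$ with $\lam\ne0$, we put $\Exp(a)=\prod(1-x)^{-n_x}$. Thus $\Exp(q^{-s}[V])$ is the unramified $L$-factor of $V$ at the point $s$.

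\subsection{Some results from \cite{BK} and \cite{BFGM}}\label{SS:BK}
Let $P=LU$ be a standard parabolic subgroup and let $P^-$ be the opposite one. Write $\rho=\rho_L+\rho_P$ for the half-sum of the positive roots. Let $X_P$ be the affine closure of $[P^-,P^-]\backslash G$. Braverman and Kazhdan \cite{BK} constructed Fourier transforms between such spaces, and found a $K$-invariant function $c_P$ compatible with all of them.

To describe it, decompose $\fu^\vee$ into irreducible modules under the center of $L^\vee$ and a principal $\mathfrak{sl}_2\subset\fl^\vee$. Let the $i$-th summand have central weight $\theta_i$ and dimension $n_i$, and set
\begin{equation}\label{E:d}
\bd=\sum_i q^{-(n_i+1)/2}e^{\theta_i}.
\end{equation}
Then, with $\theta$ running over the cocharacters of $L/[L,L]$,
\begin{equation}\label{E:cP}
\sum_\theta q^{-\la\rho_P,\theta\ra}c_P(t^\theta)e^\theta=\Exp(\bd).
\end{equation}
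As observed in \cite{BK}, Theorem 7.3 of \cite{BFGM} shows that $c_P$ is also the trace of Frobenius on the intersection complex of Drinfeld's compactification $\overline{\operatorname{Bun}}_P$. This compactification is a finite-dimensional model of the arc space of $X_P$. So the singularities of that arc space encode an $L$-function.

\subsection{Generalization to spherical varieties}\label{SS:gen}
The Frobenius trace on the intersection complex of the arc space makes sense for any variety $X$ \cite{BNS}. We denote it by $\Phi_X$; the normalization is fixed in \S\ref{SS:Phi}. Sakellaridis proposed that for every affine spherical $X$ this is the basic vector of a Schwartz space, and that it represents a local $L$-function (see \cite{Sa12} and the introduction of \cite{SW}). The conjecture is the unramified local input of his program for a common treatment of the Godement--Jacquet and Rankin--Selberg methods. For recent work on the Schwartz spaces themselves see \cite{Hsu,Getal}.

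For smooth $X$ the function $\Phi_X$ is essentially the characteristic function of $X(\cO)$, and the problem belongs to harmonic analysis; see \cite{Sa13,Sa18,BZSV}. Among singular varieties, the horospherical spaces of \cite{BFGM} were followed by toric varieties and $L$-monoids \cite{BNS}. The most general result known to us is that of Sakellaridis and Wang \cite{SW}. They treat varieties whose dual group is $G^\vee$, and express $\Phi_X$ through a crystal. They conjecture that this crystal comes from a representation of $G^\vee$, and prove this in many cases. Their argument uses a semismallness property which fails for general $X$.

Let $X$ be a normal affine spherical $G$-variety. Let $X^\bullet$ be its open $G$-orbit and $X^\circ=x_0B$ its open $B$-orbit. We assume throughout:

\smallskip
(H1) the stabilizer of $x_0$ in $B$ is connected;

(H2) $X^\bullet$ has a volume form $\omega$ on which $G$ acts by a character $\eta$.
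\smallskip

\noindent
We also assume that $X$ is a sufficiently general reduction of a complex variety and that $k$ is large enough; see \S\ref{SS:conv}.

Let $P=LU$ be the stabilizer of $X^\circ$. The quotient $X^\circ/U$ is a torus $A$, which is a quotient of $L$. Let $\Lam$ be its cocharacter lattice and $\Lam^*$ the dual lattice. In $\Lam\otimes\mathbb R$ we have the cone $\cV$ of $G$-invariant valuations, and the cone $\cC$ dual to the highest weights of $k[X]$. Put
$$x_\lam=x_0t^\lam\quad(\lam\in\Lam),\qquad \Lam^-=\Lam\cap\cV\cap\cC,\qquad \kappa=2\rho_P+\eta\in\Lam^*.$$
The $K$-orbits on $X(\cO)\cap X^\bullet(F)$ are the sets $x_\theta K$ with $\theta\in\Lam^-$.

The dual group $G_X^\vee$ of \cite{SV,KS} has maximal torus $A^\vee$ and antidominant chamber $\cV$. We write $W_X$ for its Weyl group and $\fn_X$ for the sum of its positive root spaces. Put $\Delta=\prod_{\alpha>0}(1-e^\alpha)$, where $\alpha$ runs over its positive roots. Here is the qualitative form of our main result.

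\begin{Thm}\label{T:L}
There is a finite-dimensional graded representation $V^+=\bigoplus_{i\geq1}V_i^+$ of $A^\vee$, with weights in $\cC\setminus0$, which has the following properties.
\begin{enumerate}
\item For every $\theta\in\Lam^-$, the number $q^{-\la\kappa,\theta\ra/2}\Phi_X(x_\theta)$ is the coefficient of $e^\theta$ in
$$\Delta\cdot\Exp\Big(\sum_i q^{-i/2}[V_i^+]\Big).$$
\item For every $i$, the space $V_i^+\oplus(V_i^+)^*$ is the sum of the non-zero weight spaces of a representation of $G_X^\vee$.
\end{enumerate}
\end{Thm}

Thus the squared modulus of the series in (1) is, up to a constant, the Weyl density of $G_X^\vee$ times a finite product of $L$-factors of $G_X^\vee$. This is the form in which $L$-functions appear in \cite{Sa13,SW}.

\subsection{The formula for $\Phi_X$}
We now describe $V^+$. We keep the symbol $\bd$ for the image of \eqref{E:d} under the map of cocharacter lattices induced by $L/[L,L]\to A$.

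A \emph{color} is a $B$-stable prime divisor $D\subset X^\bullet$. It has a valuation $\nu_D\in\Lam\cap\cC$. Following \cite{BZSV}, we single out the colors attached to even-dimensional spheres and call them \emph{even} (\S\ref{SS:roots}). For each $W_X$-orbit which contains the valuation $\nu$ of an even color, take the irreducible $G_X^\vee$-module with extremal weight $\nu$. Take it twice if two even colors have the valuation $\nu$. Let $E_{\rm col}$ be the sum of these modules, and $E^+_{\rm col}$ the sum of its weight spaces with weights in $\cC$.

Call $\theta\in\Lam^-\setminus0$ \emph{rigid} if the arc $x_\theta$ can be deformed in $X$ only by the action of $G(\cO)$ and by translation of $t$. The precise definition is in \S\ref{SS:models}. The set $\Theta$ of rigid elements consists of indecomposable elements of the monoid $\Lam^-$, so it is finite. Let $V_\theta$ be the irreducible $G^\vee_X$-module of lowest weight $\theta$, and put
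$$E^+=E_{\rm col}^+\oplus\bigoplus_{\theta\in\Theta}V_\theta.$$

\begin{Thm}\label{T:main}
For every $\theta\in\Lam^-$, the number $q^{-\la\kappa,\theta\ra/2}\Phi_X(x_\theta)$ is the coefficient of $e^\theta$ in
\begin{equation}\label{E:main}
\Exp(\bd)\cdot\prod_{\alpha>0}(1-e^\alpha)(1-q^{-1}e^\alpha)\cdot\Exp\big(q^{-1/2}[E^+]\big).
\end{equation}
More precisely, \eqref{E:main} is the series $\As(\Phi_X)$ of asymptotics defined in \S\ref{SS:As}.
\end{Thm}

\subsection{Examples}
For $X=X_P$ only the first factor of \eqref{E:main} is present. For a toric variety only the last one is present, and $\Theta$ is the Hilbert basis of $\cC\cap\Lam$, as in \cite{BNS}. For smooth $X$ the answer has the shape described in \cite{BZSV}.

If $G_X^\vee=G^\vee$, then $P=B$ and $\bd=q^{-1}[\fn_X]$, so \eqref{E:main} equals $\Delta\cdot\Exp(q^{-1/2}[E^+])$. The formula of \cite{SW} is the same, with the weights of their crystal in place of those of $E^+$. Hence, under our hypotheses, their conjecture holds at the level of characters.

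Now let $X$ be any normal affine embedding of $Sp_{2n}\backslash GL_{2n}$ or of $(F_4\backslash E_6)\times\mathbb G_m$. These are covered by none of the results on singular varieties quoted above. With $r=2$ and $r=4$ respectively, \eqref{E:main} becomes
$$\prod_{\alpha>0}\frac{1-e^\alpha}{1-q^{-r}e^\alpha}\cdot\prod_{\theta\in\Theta}\Exp\big(q^{-1/2}[V_\theta]\big).$$

\medskip\noindent
{\it Remarks.} 1. The proof needs no dimension estimates. We show that $\As(\Phi_X)$ satisfies functional equations under $W_X$, that the ratio $\As(\Phi_X)/\Exp(\bd)$ is self-dual, and that its antidominant coefficients have small weights. These three properties determine it. The treatment of asymptotics through the Iwahori--Hecke algebra follows Casselman--Shalika and \cite{Sa13,Sa18}. The finite-dimensional models and their compactification are adapted from \cite{BFGM,SW}. Formula \eqref{E:cP} for $\Phi_{X_P}$ is used in the proof and is not reproved.

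2. We compute Frobenius traces, and not the individual cohomology groups of the stalks. For rigidity we give a necessary and a sufficient combinatorial condition (Lemma \ref{L:rigid}), but no complete criterion. Hypothesis (H1) excludes spaces such as $O_n\backslash GL_n$, which have spherical roots of type N in the sense of \cite{SV}.

\subsection{Contents}
Section \ref{S:series} contains two lemmas on formal series. Section \ref{S:sph} recalls the structure of spherical varieties and studies $E_{\rm col}$. The functional equations are proved in Section \ref{S:FE} and the self-duality in Section \ref{S:dual}. Section \ref{S:proof} combines them.

\section{Self-dual series}\label{S:series}

\subsection{The ring of coefficients}
Let $k_j$ be the extension of $k$ of degree $j$. Let $\cK$ be the integral group ring of the group of $q$-Weil numbers of integral weight; $q$ has weight $2$. An element $a=\sum n_\xi[\xi]$ is determined by the numbers $a(j)=\sum n_\xi\xi^j$. If a quantity is defined over every $k_j$ and takes the values $a(j)$, we identify it with $a$. Point counts and Frobenius traces on mixed complexes are of this kind.

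The cone $\cC$ is strictly convex. Let $\cK[[\cC]]$ be the ring of series $\sum_{\lam\in\cC\cap\Lam}a_\lam e^\lam$. A \emph{monomial} is an element $x=\xi e^\lam$, and its weight is that of $\xi$. The rule $\Exp(\sum n_xx)=\prod(1-x)^{-n_x}$ is a bijection from series with constant term $0$ to series with constant term $1$. Its inverse is denoted $\Log$.

Define an additive involution by $(\xi e^\lam)^\dagger=q^{-1}\xi^{-1}e^\lam$. We call $a$ \emph{self-dual} if $a^\dagger=a$. The involution exchanges the weights $w$ and $-2-w$. So a self-dual series vanishes if all its weights are $\leq-2$, or if all are $\geq0$.

\subsection{Euler products}\label{SS:Euler}
Let $C=\mathbb P^1$. Fix generators $\chi_1,\dots,\chi_r$ of the monoid of highest weights of $k[X]$, and put $\cA^\lam=\prod_i\operatorname{Sym}^{\la\chi_i,\lam\ra}C$. A divisor $\sum\lam_c\cdot c$ of degree $\lam$ on $C_{k_j}$, with coefficients in $\cC\cap\Lam$, gives a $k_j$-point of $\cA^\lam$.

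Let $p\in\cK[[\cC]]$ have constant term $1$. Its \emph{Euler product} is the function on $\cA^\lam(k_j)$ equal to $\prod_cp_{\lam_c}([k(c):k])$ at such a point, and to $0$ at the other points.

\begin{Lem}\label{L:Euler}
Suppose that for every $\lam$ there is a Verdier self-dual class in the Grothendieck group of sheaves on $\cA^\lam$ whose trace function over every $k_j$ is the Euler product of $p$. Then $\Log p$ is self-dual.
\end{Lem}

\begin{proof}
Addition of divisors is a finite map, so the convolution which it defines commutes with Verdier duality. Let $a$ be a series without constant term whose coefficients $a_\mu$ are classes of Frobenius modules. Push the constant sheaf $a_\mu$ forward along $C\to\cA^\mu$, $c\mapsto\mu\cdot c$, and sum over $\mu$. Let $\mathcal E(a)$ be the class of the symmetric algebra of this sum with respect to convolution.

The trace function of $\mathcal E(a)$ is the Euler product of $\Exp(a)$. The dualizing complex of $C^n$ is $\Ql[2n](n)$, so the dual of $\mathcal E(a)$ is $\mathcal E(a^\dagger)$. Since $\mathcal E$ takes sums to convolutions, both statements extend to arbitrary $a$.

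A class is determined by its trace functions over all the $k_j$. For $a=\Log p$ the hypothesis therefore gives $\mathcal E(a)=\mathcal E(a^\dagger)$. Evaluating at the divisors $\lam\cdot0$, we get $\Exp(a)=\Exp(a^\dagger)$.
\end{proof}

The next lemma says that self-duality is a strong restriction on a polynomial. We grade monomials by a homomorphism $\deg:\Lam\to\ZZ$.

\begin{Lem}\label{L:quad}
Let $N=1+N_1+N_2\in\cK[[\cC]]$ be a finite sum, with $N_i$ homogeneous of degree $i$, and put $v=-\Log N$. Let $x_1,x_2$ be monomials of degree $1$ and weight $\leq-2$ such that $v-x_1-x_2$ is self-dual. Assume that $q$ and the Weil numbers occurring in $N,x_1,x_2$ generate a torsion-free group $\Gamma_0$. Then $v=x_1+x_2$.
\end{Lem}

\begin{proof}
Put $\Gamma=\Gamma_0\times\Lam$. The homogeneous components $v_n$ of $v$ lie in $\ZZ[\Gamma]$. For a unitary character $\tau$ of $\Gamma$ write
$$1+\tau(N_1)z+\tau(N_2)z^2=(1-b_1z)(1-b_2z),\qquad p_n(\tau)=b_1^n+b_2^n.$$
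Taking logarithms and applying M\"obius inversion gives
\begin{equation}\label{E:Mob}
n\,\tau(v_n)=\sum_{i\mid n}\mu(i)\,p_{n/i}(\tau^i).
\end{equation}

Let $b$ be the maximum of $|b_1|$ and $|b_2|$ over all $\tau$. We claim that $b\leq1$. If not, choose $\tau$ with $|b_1|>b^{1/2}$ and $\tau(q)\neq1$. This is possible because the first condition is open and the second is dense. Put $\tau'(\xi e^\lam)=\tau(\xi^{-1}e^\lam)$. For $n\geq2$ self-duality gives $\tau(v_n)=\tau(q)^{-1}\tau'(v_n)$. By \eqref{E:Mob},
$$p_n(\tau)-\tau(q)^{-1}p_n(\tau')=O(n\,b^{n/2}).$$
So the coefficient of $b_1^n$ on the left vanishes. That coefficient is a positive integer minus $\tau(q)^{-1}$ times a non-negative integer. It cannot vanish, since $|\tau(q)|=1$ and $\tau(q)\ne1$. This proves the claim.

Now \eqref{E:Mob} shows that $\sup_\tau|\tau(v_n)|\to0$. The coefficients of $v_n$ are integers, so $v_n=0$ for large $n$. Thus $N$ is a finite product of powers of binomials $1-x$. By unique factorization in $\CC[\Gamma]$ we get $N=\prod(1-\zeta_iu_i)$, where the $\zeta_i$ are roots of unity and the $u_i$ are monomials of positive degree. Their degrees add up to at most $2$.

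The element $v_1$ is the sum of those $\zeta_iu_i$ which have degree $1$, and
$$v_1-v_1^\dagger=x_1+x_2-x_1^\dagger-x_2^\dagger.$$
There is no cancellation on the right. Hence $N$ has two factors, and the $i$-th one is either $1-x_i$ or $1+x_i^\dagger$. A factor $1-x_i$ contributes nothing to $v_2$. A factor $1+x_i^\dagger$ contributes $(x_i^\dagger)^2$, which has weight $\geq0$. Since $v_2$ is self-dual, no such factor occurs.
\end{proof}

\section{Digression on spherical varieties}\label{S:sph}

\subsection{Conventions}\label{SS:conv}
The following facts are standard over $\CC$; see \cite{Ti}. One can choose $x_0$ so that its stabilizer in $P$ is a subgroup $L_0$ with $[L,L]\subset L_0\subset L$, and then $A=L/L_0$. By (H1) the map $\Lam_T\to\Lam$, $z\mapsto\bar z$, is onto. It takes antidominant elements into $\cV$. We fix a section $A\to T$. The group $R=AU$ then acts simply transitively on $X^\circ$.

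For $\chi\in\Lam^*$ let $f_\chi$ be the $B$-eigenfunction of weight $\chi$ with $f_\chi(x_0)=1$. For $x\in X^\circ(F)$ define $\val x\in\Lam$ by $\la\chi,\val x\ra=\ord f_\chi(x)$. The value of $\omega$ on a basis of $\Lie R$ is a non-zero multiple of $f_\kappa$. The function $\prod f_{\chi_i}$ vanishes exactly on $X\setminus X^\circ$, and its weight is positive on all coroots of $U$. In particular these coroots map into $\cC\setminus0$.

Fix a smooth projective toroidal embedding $\widetilde X$ of $X^\bullet$. The complement $\widetilde X^\circ$ of the closures of the colors is $P$-stable and meets every $G$-orbit. It is isomorphic to $\overline A\times U$, where $\overline A$ is a toric variety whose fan has support $\cV$.

We spread out these objects, and the varieties $X_\gam$ of \S\ref{SS:roots}, over a finitely generated subring of $\CC$. After one element is inverted, the facts quoted in this section hold for the reduction at every maximal ideal. In this paper $X$ is such a reduction, and $k$ is any finite field containing a suitable finite extension of the residue field.

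Let $I\subset K$ be the preimage of $B(k)$. For a highest weight $\chi$ of $k[X]$, let $\|x\|_\chi$ be the maximum of $|f(x)|$ over the functions $f$ in the $G$-module generated by $f_\chi$. The next lemma is well known.

\begin{Lem}\label{L:Cartan}
\begin{enumerate}
\item $X^\bullet(F)$ is the disjoint union of the sets $x_\theta K$, $\theta\in\Lam\cap\cV$. For such $\theta$ we have $x_\theta I=x_\theta B(\cO)$.
\item If $x\in x_\theta K\cap X^\circ(F)$, then $\val x=\theta+\sum n_D\nu_D$ with integers $n_D\geq0$. If all $n_D$ vanish, then $x\in x_\theta R(\cO)$.
\item If $x\in x_\theta K$, then $\|x\|_\chi=q^{-\la\chi,\theta\ra}$. Hence $x\in X(\cO)$ if and only if $\theta\in\cC$.
\end{enumerate}
\end{Lem}

\begin{proof}
A point of $X^\bullet(F)$ extends to an arc in $\widetilde X$. Since $k$ is large, an element of $G(k)$ moves this arc into $\widetilde X^\circ$. It then lies in $x_\theta R(\cO)$ for some $\theta\in\cV$. The element $\theta$ records the orders of contact with the boundary divisors, so it is $K$-invariant. As $I$ preserves $\widetilde X^\circ(\cO)$, we get (1).

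For (2), pull back the divisor of $f_\chi$ to the arc; $n_D$ is the order of contact with $\overline D$. For (3), note that every translate of $f_\chi$ has the same orders along the boundary divisors as $f_\chi$. So it is $f_\chi$ times a regular function on $\widetilde X^\circ$.
\end{proof}

\subsection{Spherical roots}\label{SS:roots}
The cone $\cV$ is given by the inequalities $\la\gam,\cdot\ra\leq0$, where $\gam$ runs over the \emph{spherical roots}. These are primitive elements of $\Lam^*$. The orthogonal reflections
$$s_\gam(\lam)=\lam-\la\gam,\lam\ra\gam^\vee$$
generate $W_X$. Each $s_\gam$ is induced by an element of the Weyl group of the support of $\gam$ which fixes $\rho_L$ \cite{Kn94}.

The possible pairs $(\gam,L)$ are known from the classification of varieties of rank one; see \cite{Lu,Wa}. By (H1) the lattice $\Lam^*$ is saturated in the character lattice of $T$, so $\gam$ is not twice a root. The remaining cases are listed below. The $\beta_i$ are the simple roots of the support in Bourbaki's numbering. In the rows with even $m$, the root $\gam$ is the listed element or half of it.

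\medskip
\begin{center}\small
\begin{tabular}{l|l|l|l}
support & $\gam$ & not in $L$ & \\ \hline
$A_1$ & $\beta_1$ & $\beta_1$ & $m=1$\\
$B_n$, $n\geq2$ & $\beta_1+\dots+\beta_n$ & $\beta_1$ & $m=2n-1$\\
$G_2$ & $2\beta_1+\beta_2$ & $\beta_1$ & $m=5$\\
$A_1\times A_1$ & $\beta_1+\beta_1'$ & $\beta_1,\beta_1'$ & $m=2$\\
$D_n$, $n\geq3$ & $2\beta_1+\dots+2\beta_{n-2}+\beta_{n-1}+\beta_n$ & $\beta_1$ & $m=2n-2$\\
$B_3$ & $\beta_1+2\beta_2+3\beta_3$ & $\beta_3$ & $m=6$\\ \hline
$A_n$, $n\geq2$ & $\beta_1+\dots+\beta_n$ & $\beta_1,\beta_n$ & $(n-1,\,n-1)$\\
$B_n$, $n\geq2$ & $\beta_1+\dots+\beta_n$ & $\beta_1,\beta_n$ & $(n-1,\,n-1)$\\
$C_n$, $n\geq3$ & $\beta_1+2\beta_2+\dots+2\beta_{n-1}+\beta_n$ & $\beta_2$ & $(2n-2,\,2n-4)$\\
$C_n$, $n\geq3$ & $\beta_1+2\beta_2+\dots+2\beta_{n-1}+\beta_n$ & $\beta_1,\beta_2$ & $(2n-3,\,2n-3)$\\
$F_4$ & $\beta_1+2\beta_2+3\beta_3+2\beta_4$ & $\beta_4$ & $(10,\,4)$\\
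$G_2$ & $\beta_1+\beta_2$ & $\beta_1,\beta_2$ & $(1,\,1)$
\end{tabular}
\end{center}
\medskip

The simple root $\alpha_\gam$ of $G_X^\vee$ is the multiple of $\gam^\vee$ whose pairing with the listed element is $2$. It is the image of a positive coroot, so it lies in $\cC$.

We say that the first six rows are of \emph{sphere type}. For such $\gam$, let $Q=MU_Q$ be the parabolic subgroup generated by $P$ and the support of $\gam$, and put $X_\gam=X^\circ Q/U_Q$. This is a homogeneous spherical $M$-variety with lattice $\Lam$ and single spherical root $\gam$ \cite{Kn14}. Its quotient by the center of $M$ is the quadric
\begin{equation}\label{E:sphere}
S^{m+1}=\{(a,a',w)\in\mathbb A^1\times\mathbb A^1\times\mathbb A^m:\ aa'+\mathsf q(w)=1\},
\end{equation}
or possibly $S^{m+1}/\pm1$ if $m$ is even. Here $\mathsf q$ is a non-degenerate quadratic form, and the colors are the components of $\{a=0\}$. In particular $X_\gam$ is affine. It satisfies (H1), and it satisfies (H2) with the form induced by $\omega$, which gives the same $\kappa$.

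For $m=1$ there are two colors, and their valuations add up to $\alpha_\gam$. For $m>1$ there is one color. Its valuation is $\alpha_\gam/2$ if $m$ is odd, and $\alpha_\gam$ if $m$ is even. For odd $m$, let $\cD(\gam)$ be the set of these colors, viewed as colors of $X$. For all other spherical roots put $\cD(\gam)=\emptyset$. The \emph{even colors} are the elements of $\bigcup_\gam\cD(\gam)$.

In the last six rows $\gam$ is a root of $G$ orthogonal to the roots of $L$. The positive coroots made negative by its reflection are $\gam^\vee$ and certain coroots whose pairing with $\gam$ is $1$. The root spaces of the latter form two irreducible modules over the principal $\mathfrak{sl}_2\subset\fl^\vee$. The last column gives their dimensions.

For a series $a\in\cK[[\cC]]$ put
$$\red_\gam a=\sum_{\la\gam,\lam\ra>0}(a_\lam-a_{s_\gam\lam})e^\lam.$$
This is again supported in $\cC$. The series $a-\red_\gam a$ is $s_\gam$-invariant, and $a$ is $s_\gam$-invariant exactly when $\red_\gam a=0$. For example, $\red_\gam[\fn_X]=e^{\alpha_\gam}$. In the last six rows we have
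\begin{equation}\label{E:redd}
\red_\gam\bd=q^{-1}e^{\gam^\vee}+x_1+x_2,
\end{equation}
where $x_1,x_2$ are monomials of weight $\leq-2$ whose exponents have pairing $1$ with $\gam$.

\begin{Lem}\label{L:E}
\begin{enumerate}
\item The module $E_{\rm col}$ is isomorphic to its dual. Each of its weights lies in $\cC\setminus0$ or in $-\cC\setminus0$.
\item $\red_\gam[E^+_{\rm col}]=\sum_{D\in\cD(\gam)}e^{\nu_D}$ for every spherical root $\gam$.
\item No exponent of $\Delta\cdot[E_{\rm col}^+]$ lies in $\cV$.
\end{enumerate}
\end{Lem}

\begin{proof}
An even color $D$ has the following property:

\smallskip\noindent
$(*)$ $\la\gam,\nu_D\ra\leq0$ unless $D\in\cD(\gam)$. In that case $\la\gam,\nu_D\ra=1$, and $s_\gam\nu_D=-\nu_{D'}$ for some $D'\in\cD(\gam)$.
\smallskip

\noindent
For $m=1$ this is one of Luna's axioms \cite{Lu}. For $m>1$ it holds because $2\nu_D$ is a simple root of $G_X^\vee$.

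By $(*)$, two even colors can share a valuation $\nu$ only if $2\nu$ is a simple root. Suppose $2\nu$ is a simple root and $\nu'\in W_X\nu$ is the valuation of an even color. Then $2\nu'$ is a positive root made negative by a simple reflection, so it is simple. An irreducible root system has at most one simple root divisible by $2$ in the weight lattice, so $\nu'=\nu$. Thus the multiplicities in the definition of $E_{\rm col}$ are well defined.

Let $\Sigma$ be the set of valuations of even colors, and let $V$ be an irreducible summand of $E_{\rm col}$. Denote its extremal vectors by $v_\nu$. Let $V^+$ be the $\fn_X$-module generated by those with $\nu\in\Sigma$. Let $V^-$ be the module over the opposite subalgebra generated by those with $\nu\in-\Sigma$. Let $\mathsf e_\gam,\mathsf f_\gam$ be the Chevalley generators.

Let $\nu\in\Sigma$. By $(*)$, the vector $\mathsf f_\gam v_\nu$ vanishes unless $\nu$ comes from $\cD(\gam)$. In that case it is a multiple of $v_{s_\gam\nu}$, and $s_\gam\nu\in-\Sigma$. Applying $(*)$ again, we see that every $\mathsf e_{\gam'}$ takes $v_{s_\gam\nu}$ into $V^+$. Commuting $\mathsf f_\gam$ past the $\mathsf e_{\gam'}$, we find that
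$$V^+\oplus\operatorname{span}\{v_{s_\gam\nu}:\ \nu\text{ is extremal and comes from }\cD(\gam)\}$$
is stable under $\mathsf e_\gam$ and $\mathsf f_\gam$. The symmetric statement holds for $V^-$. Hence $V^++V^-$ is a submodule, so it equals $V$. The weights of $V^\pm$ lie in $\pm\cC\setminus0$. Also $W_X\Sigma=-W_X\Sigma$ by $(*)$. This proves (1) and (2).

The space $V^+$ is a sum of Demazure modules, none of which contains the lowest weight vector. Demazure modules are spanned by subsets of a single basis, and their intersections are sums of Demazure modules \cite{Ka,Li}. So it is enough to prove (3) for the character $\partial_we^\mu$ of one proper Demazure module. Here $\mu$ is the highest weight and $\partial_w$ is the Demazure operator.

Let $(f,g)$ be the constant term of $fg\Delta$. The simple Demazure operators are symmetric for this pairing. For antidominant $\lam$, the coefficient in question is therefore
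$$(\partial_we^\mu,e^{-\lam})=(e^\mu,\partial_{w^{-1}}e^{-\lam}).$$
The left side vanishes unless $\lam\geq w_0\mu$, and the right side vanishes unless $\lam\leq w_0\mu$. For $\lam=w_0\mu$ the coefficient is the multiplicity of the lowest weight in the Demazure module, which is $0$.
\end{proof}

\section{Asymptotics and functional equations}\label{S:FE}

Everything in this section applies to the varieties $X_\gam$ as well as to $X$.

\subsection{The series $\As$ and $\Rad$}\label{SS:As}
Let $\cH$ be the algebra of compactly supported $I$-biinvariant measures on $G(F)$. We refer to \cite{HKP} for its structure. For antidominant $z\in\Lam_T$, let $\tau_z\in\cH$ be the probability measure on $It^zI$. These elements are invertible, and $z\mapsto\tau_z$ extends to a homomorphism on $\Lam_T$.

For $\theta\in\Lam\cap\cV$, let $\mu_\theta$ be the $I$-invariant probability measure on $x_\theta I$. For antidominant $z$, Lemma \ref{L:Cartan}(1) gives
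$$x_\theta It^zI=x_\theta B(\cO)t^zI=x_{\theta+\bar z}I,$$
so $\mu_\theta\tau_z=\mu_{\theta+\bar z}$. It follows that $\mu_{\bar z}=\mu_0\tau_z$ depends only on $\bar z$ for every $z\in\Lam_T$, and that this extends the definition of $\mu_\lam$ to all $\lam\in\Lam$.

For a $K$-invariant function $\phi$ on $X^\bullet(F)$ put
$$\As(\phi)=\sum_{\lam\in\Lam}q^{-\la\kappa,\lam\ra/2}\la\mu_\lam,\phi\ra e^\lam,\qquad
\Rad(\phi)=\sum_{\lam\in\Lam}q^{-\la\kappa,\lam\ra/2}\int_{U(F)}\phi(x_\lam u)\,du\ e^\lam.$$
Here $U(\cO)$ has volume $1$. By construction,
\begin{equation}\label{E:exact}
\As(\phi)_\theta=q^{-\la\kappa,\theta\ra/2}\phi(x_\theta)\qquad\text{for }\theta\in\Lam\cap\cV.
\end{equation}
Let $\delta_\theta$ be $q^{\la\kappa,\theta\ra/2}$ times the characteristic function of $x_\theta K$.

\begin{Lem}\label{L:As}
\begin{enumerate}
\item If $\As(\delta_\theta)_\lam\neq0$, then $\lam-\theta\in\cC$. If moreover $z$ is antidominant and $\lam+\bar z\in\cV$, then $\lam-\theta$ lies in a finite set which depends only on $z$.
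\item $\Rad(\delta_\theta)=\As(\delta_\theta)\cdot\Exp(\bd^\dagger-\bd)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Choose such a $z$ and write $\mu_\lam=\mu_{\lam+\bar z}\tau_z^{-1}$. The measure $\tau_z^{-1}$ is supported on double cosets $Kt^{-z'}K$ with $z'$ in the convex hull of $Wz$. For $g$ in such a coset,
$$\|x\|_\chi\leq q^{-\la\chi,z\ra}\|xg\|_\chi,\qquad \|xg\|_\chi\leq q^{\la\chi,w_0z\ra}\|x\|_\chi.$$
Take $x\in x_{\lam+\bar z}I$ with $xg\in x_\theta K$. Lemma \ref{L:Cartan}(3) gives $0\leq\la\chi,\lam-\theta\ra\leq\la\chi,w_0z-z\ra$ for every highest weight $\chi$.

(2) Let $U_B^-$ be the unipotent radical of the opposite Borel subgroup. The compactly supported $I$-invariant measures on $T(\cO)U_B^-(F)\backslash G(F)$ form a free $\cH$-module of rank one. It is generated by the probability measure $\mu'$ on the $I$-orbit of the base point, and $\mu'\tau_z$ is the probability measure on the orbit of $t^z$.

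Let $\phi=\delta_\theta$. Define a $K$-invariant function $\phi'$ on this space by $\la\mu'h,\phi'\ra=\la\mu_0h,\phi\ra$ for $h\in\cH$. Then $\phi'(t^z)=\la\mu_{\bar z},\phi\ra$ depends only on $\bar z$. By the Iwasawa decomposition, $\phi'$ is left invariant under $L_0(F)$.

Let $z_1$ and $z+z_1$ be antidominant. Take for $h$ the product of $\tau_{z+z_1}$ and the probability measure on $It^{-z_1}I$. We find that $\phi(x_{\bar z}u)$ and $\phi'(t^zu)$ have the same average over $u\in t^{z_1}U(\cO)t^{-z_1}$. These groups exhaust $U(F)$, so
$$\int_{U(F)}\phi(x_{\bar z}u)\,du=\int_{U(F)}\phi'(t^zu)\,du.$$
The right side is a finite sum by (1). The Gindikin--Karpelevich formula now gives
$$\Rad(\phi)=\As(\phi)\prod_{\beta^\vee}\frac{1-q^{-1+\la\rho_L,\beta^\vee\ra}e^{\bar\beta^\vee}}{1-q^{\la\rho_L,\beta^\vee\ra}e^{\bar\beta^\vee}},$$
where $\beta^\vee$ runs over the weights of $\fu^\vee$. The product telescopes along each $\mathfrak{sl}_2$-module and equals $\Exp(\bd^\dagger-\bd)$.
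\end{proof}

The coefficients of $\Rad(\delta_\theta)$ are point counts of constructible sets, times powers of $q^{1/2}$. So they lie in $\cK$, and by (2) so do the coefficients of $\As(\delta_\theta)$.

Fix a spherical root $\gam$. Put $s=s_\gam$, and let $e^\lam$ have degree $\la\gam,\lam\ra$.

\begin{Prop}\label{P:FE}
There is a finite sum $N=1+N_1+N_2\in\cK[[\cC]]$, with $N_i$ homogeneous of degree $i$, such that
$$\frac{N}{1-e^{\gam^\vee}}\,\As(\delta_\theta)$$
is $s$-invariant for every $\theta\in\Lam\cap\cV$.
\end{Prop}

\begin{proof}
We first work over one field, with complex coefficients. Let $f\mapsto f^*$ be the linear involution $e^\lam\mapsto e^{-\lam}$ of $\CC[\Lam]$.

{\it Step 1: the Hecke action.} Let $\iota(e^\lam)$ be the $K$-average of $q^{-\la\kappa,\lam\ra/2}\mu_\lam$. This defines a surjection $\iota$ from $\CC[\Lam]$ onto the space $\mathcal M$ of compactly supported $K$-invariant measures on $X^\bullet(F)$. The elements $\iota(e^\theta)$, $\theta\in\Lam\cap\cV$, form the basis dual to the $\delta_\theta$. This basis is orthogonal for the symmetric form $(m,m')=\la m,m'/|\omega|\ra$.

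The center of $\cH$ consists of the elements $\sum c_zq^{-\la\rho+\eta/2,z\ra}\tau_z$ with $W$-invariant $c$. Such an element takes $\iota(f)$ to $\iota(hf)$, where
$$h=\sum c_zq^{-\la\rho_L,z\ra}e^{\bar z}.$$
These $h$ form a subring $\cZ\subset\CC[\Lam]$, over which $\CC[\Lam]$ is finite. Transposition replaces $c_z$ by $c_{-z}$. Applying the longest element of the Weyl group of $L$, we see that the transpose of $h$ is $h^*$.

The $\cZ$-module $\mathcal M$ is torsion-free. Indeed, if $h$ kills $m$, then $(\iota(h^*f),m)=0$ for all $f$. This says that $h\cdot\As(m/|\omega|)=0$. Series supported in finitely many translates of $\cC$ form a domain. So $h=0$ or $m=0$, by Lemma \ref{L:As}(1) and \eqref{E:exact}.

The ring $\cZ$ consists of the restrictions of the $W$-invariant functions on $T^\vee$ to the coset $q^{-\rho_L}A^\vee$. Hence the fraction field of $\CC[\Lam]$ is Galois over that of $\cZ$, and its Galois group $W'$ is induced by the elements of $W$ preserving the coset. Since $\rho_L$ is orthogonal to $\Lam^*$, such elements fix $\rho_L$. So $W'$ acts through orthogonal automorphisms of $\Lam$. By torsion-freeness, $\ker\iota$ is the common kernel of finitely many maps
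\begin{equation}\label{E:forms}
f\mapsto\sum_{w\in W'}S_w\cdot w(f),\qquad S_w\in\CC[\Lam].
\end{equation}

{\it Step 2: a relation along the wall.} Choose $\zeta\in\Lam\cap\cV$ of degree $0$, lying on no other wall of $\cV$, whose stabilizer in $W'$ is contained in $\{1,s\}$. Choose $\lam_0$ of degree $1$ and put $\lam_n=\lam_0+n\zeta$. Expanding $\iota(e^{\lam_n})$ in our basis, we get
$$e^{\lam_n}N^*\in\ker\iota,\qquad N=1-\sum_{\theta\in\Lam\cap\cV}\As(\delta_\theta)_{\lam_n}e^{\lam_n-\theta}.$$
The non-constant terms of $N$ have positive degree. By Lemma \ref{L:As}(1), the support of $N$ lies in a finite subset of $\cC$ which depends neither on $n$ nor on the field.

Apply one of the maps \eqref{E:forms} to $e^{\lam_n}N^*$. The term indexed by $w$ is supported at bounded distance from $nw\zeta$. So for large $n$ the sum over each coset of the stabilizer of $\zeta$ vanishes separately. These partial sums still vanish if $e^{\lam_n}N^*$ is multiplied by an $s$-invariant element. Fix such an $n$ and put $r=e^{\lam_0}N^*$. We have shown that
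\begin{equation}\label{E:rel}
r\cdot\CC[\Lam]^s\subset\ker\iota.
\end{equation}

Pair $\iota(r(e^\lam+e^{s\lam}))=0$ with $\delta_\theta$. We find that $J=N\cdot\As(\delta_\theta)$ satisfies $J_\nu=-J_{s\nu+\gam^\vee}$ for all $\nu$. On each line $\nu+\ZZ\gam^\vee$ the support of $J$ is bounded below, hence finite. It follows that $J/(1-e^{\gam^\vee})$ is $s$-invariant.

{\it Step 3: the degree of $N$.} Suppose that the top degree $a$ of $N$ is at least $3$. The top term of $r$ is $e^{\lam_0}$, and its lowest degree is $1-a$. Let $g$ be non-zero and homogeneous of degree $j-1\geq0$. We can cancel $e^{\lam_0}g$ by subtracting $r(g+sg)$, or $rg$ if $j=1$. The lowest degree of the subtracted element is exactly $2-a-j$, which is less than $-j$.

Choose $h=h^*\in\cZ$ of top degree $j\geq1$. Cancel its components of degrees $j,j-1,\dots,1$ in turn. We obtain $h'\equiv h$ modulo $r\,\CC[\Lam]^s$, supported in degrees $\leq0$. It has an exponent $\nu$ of degree $2-a-j$, because the later steps do not affect this degree.

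Let $\theta$ be a large multiple of $\zeta$. All exponents of $e^\theta h'$ lie in $\cV$. By \eqref{E:rel}, the basis element $\iota(e^{\theta+\nu})$ occurs in $\iota(he^\theta)$. Since $h$ is symmetric, $\iota(e^\theta)$ occurs in $\iota(he^{\theta+\nu})$. But all exponents of $he^{\theta+\nu}$ lie in $\cV$ and have negative degree. This is a contradiction.

{\it Step 4: variation of the field.} Put $v=\red_\gam\Log\As(\delta_0)+e^{\gam^\vee}$. The series $\Exp(-v)\As(\delta_0)/(1-e^{\gam^\vee})$ is $s$-invariant. Over each $k_j$, the quotient of the polynomial $N$ found above by $\Exp(-v)$ is therefore $s$-invariant. It has the form $1+(\text{positive degrees})$, so it equals $1$. Thus $\Exp(-v)\in\cK[[\cC]]$ specializes to $N$ over every $k_j$. Its support is finite by Step 2.
\end{proof}

\section{The function $\Phi_X$ and Verdier duality}\label{S:dual}

\subsection{Definition of $\Phi_X$}\label{SS:Phi}
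For a scheme $Y$ of finite type, let $Y_d$ be the union of its irreducible components of dimension $d$. Put
$$\ic_Y(y)=\sum_dq^{-d/2}\tr\big(\mathrm{Fr},\IC(Y_d)[-d]_y\big),$$
where $\IC(Y_d)[-d]$ is the constant sheaf on the smooth locus. The function $\ic_Y$ is the trace function of a Verdier self-dual class, and it is multiplicative for products.

Let $Z$ be a variety with a volume form $\omega$ on a smooth dense open subset $Z^\bullet$. Let $z\in Z(\cO)\cap Z^\bullet(F)$. By the theorem of Grinberg--Kazhdan and Drinfeld \cite{Dr}, the formal neighbourhood of $z$ in the arc space is the product of an infinite-dimensional formal disc and the formal neighbourhood of a point $y$ in a scheme $Y$ of finite type. The tangent space $T_z$ to the arc space is a lattice in the tangent space of $Z^\bullet(F)$. Let $\ord\omega(T_z)$ be the valuation of $\omega$ on a basis of this lattice. We define
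\begin{equation}\label{E:Phi}
\Phi_Z(z)=q^{(\dim T_yY+\ord\omega(T_z))/2}\,\ic_Y(y).
\end{equation}
We extend $\Phi_Z$ by zero to $Z^\bullet(F)$.

Two choices of $(Y,y)$ become \'etale locally isomorphic after multiplication by affine spaces \cite[\S1]{BNS}. So \eqref{E:Phi} is independent of the choice, and $\Phi_{Z\times Z'}=\Phi_Z\cdot\Phi_{Z'}$. If $Z$ is smooth and $\omega$ has no zeros or poles, then $\Phi_Z=1$ on $Z(\cO)\cap Z^\bullet(F)$. In general \eqref{E:Phi} is the function of \cite{BNS}, with each branch given its self-dual Tate twist as in \cite{SW}.

The function $\Phi_X$ is $K$-invariant and equals $1$ at $x_0$. The result recalled in \S\ref{SS:BK} reads
\begin{equation}\label{E:BFGM}
\Phi_{X_P}=c_P,\qquad\text{that is,}\qquad\As(\Phi_{X_P})=\Exp(\bd).
\end{equation}

\subsection{Finite-dimensional models}\label{SS:models}
Let a connected linear group $\cG$ act on an affine variety $Z$ with a free open orbit $z_0\cG$, and let $\omega$ be a semi-invariant volume form. Suppose we are given a homomorphism $\cG\to A$. Assume that the functions $F_i(z_0g)=\chi_i(g)$ extend to $Z$, and that their product vanishes outside the open orbit.

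Let $\cY^\lam(Z)$ classify $\cG$-bundles on $C$ together with a section of the associated $Z$-bundle, such that each $F_i$ becomes a non-zero section of a line bundle of degree $\la\chi_i,\lam\ra$. The zeros of the $F_i$ give a map $\pi:\cY^\lam(Z)\to\cA^\lam$.

Away from these zeros the section trivializes the bundle. So $\cY^\lam(Z)$ is a closed subspace of the Beilinson--Drinfeld Grassmannian of $\cG$ over $\cA^\lam$, and it is locally of finite type. The fibers of $\pi$ are products over the points of the divisor. The factor at a point of multiplicity $\mu$ is the set of $g\in\cG(F)/\cG(\cO)$ with $z_0g\in Z(\cO)$ whose image in $\Lam$ is $\mu$.

Let $y\in\cY^\lam(Z)$. Trivialize the bundle on the discs around the points $c$ of its divisor; the section then gives arcs $z_c$. By Beauville--Laszlo gluing, an infinitesimal deformation of $y$ together with these trivializations is the same as a deformation of the arcs $z_c$. This is the construction of \cite{Dr}; see also \cite{BNS,SW}. The tangent space at $y$ is $\bigoplus_cT_{z_c}/z_c\Lie\cG(\cO_c)$. Hence \eqref{E:Phi} gives
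\begin{equation}\label{E:model}
\ic_{\cY^\lam(Z)}(y)=\prod_cq_c^{-\ord\omega(z_c\Lie\cG(\cO_c))/2}\,\Phi_Z(z_c),
\end{equation}
where $q_c$ is the cardinality of $k(c)$.

First take $Z=X$ and $\cG=R$. The space $\cY^\lam=\cY^\lam(X)$ is of finite type, because $R$-bundles of given degree form a stack of finite type. The factor at $c$ in \eqref{E:model} is $q_c^{-\la\kappa,\val z_c\ra/2}\Phi_X(z_c)$.

For $\theta\in\Lam^-\setminus0$, the arc $x_\theta$ placed at $0\in C$ gives a point $y_\theta\in\cY^\theta$. Its orbit under $\operatorname{Aut}(C)$ is a smooth complete curve $C_\theta$. We call $\theta$ \emph{rigid} if $C_\theta$ is an irreducible component of $\cY^\theta$.

\begin{Lem}\label{L:rigid}
Let $\theta\in\Lam^-\setminus0$.
\begin{enumerate}
\item Modulo terms of weight $\leq-2$, the coefficient $\As(\Phi_X)_\theta$ equals $q^{-1/2}$ if $\theta$ is rigid, and $0$ otherwise.
\item If $\theta$ is rigid, then it is indecomposable in $\Lam^-$.
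\item Suppose $\theta$ is indecomposable, and is not of the form $\theta'+\sum n_D\nu_D$ with $\theta'\in\Lam^-$ and integers $n_D\geq0$ not all zero. Then $\theta$ is rigid.
\end{enumerate}
\end{Lem}

\begin{proof}
By \eqref{E:exact} and \eqref{E:model}, the coefficient in (1) is $\ic_{\cY^\theta}(y_\theta)$. Every component through $y_\theta$ contains $C_\theta$, and the stalks of its intersection complex are constant along this curve. If the component has dimension $d\geq2$, the support condition places the stalk of $\IC[-d]$ in degrees $\leq d-2$. By purity \cite{BBD} its weights are $\leq d-2$. So it contributes weights $\leq-2$ to $\ic$. A component of dimension $1$ is $C_\theta$ itself, and it contributes $q^{-1/2}$.

For (2), note that the orbit map $A\to X$ extends to the affine toric variety of the cone $\cV\cap\cC$, by Lemma \ref{L:Cartan}(3). If $\theta=\theta_1+\theta_2$ with $\theta_i\in\Lam^-\setminus0$, the divisors $\theta_1\cdot c_1+\theta_2\cdot c_2$ therefore lift to an irreducible surface in $\cY^\theta$ which contains $C_\theta$.

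Under the hypotheses of (3), Lemma \ref{L:Cartan}(2) shows that every point of $\cY^\theta$ lies on $C_\theta$.
\end{proof}

The following comparison of $X$ with $X_P$ is the main geometric step.

\begin{Thm}\label{T:dual}
The series $\Log\As(\Phi_X)-\bd$ is self-dual.
\end{Thm}

\begin{proof}
Let $Y$ be the affine closure of $U\backslash G$, with a $G$-invariant volume form. Let $\cG=G\times A$ act on $Z=X\times Y$ by
$$(x,y)(g,a)=(xg,a^{-1}yg).$$
The orbit of $z_0=(x_0,U)$ is open and free, and $F_i(x,Ug)=f_{\chi_i}(xg^{-1})$. The weight $\sum\chi_i$ is positive on the coroots of $U$, so $\prod F_i$ vanishes whenever $y\notin U\backslash G$. Hence it vanishes outside the open orbit, and \S\ref{SS:models} applies. Put $\overline\cY{}^\lam=\cY^\lam(Z)$.

{\it The fibers.} The fiber of $\pi$ over $\lam\cdot0$ consists of the $g\in G(F)/K$ with $x_0g\in X(\cO)$ and $Ut^{-\lam}g\in Y(\cO)$. By the Iwasawa decomposition we can write $g=t^\lam lu$, where $l$ runs over representatives of $L(F)/L(\cO)$ and $u\in U(F)/U(\cO)$. The conditions become
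$$Ul\in Y(\cO),\qquad x=x_0t^\lam lu\in X(\cO).$$
Let $-\mu(l)$ be the image of $l$ in the cocharacter lattice of $L/[L,L]$. The first condition forces $\mu(l)$ to be a sum of coroots of $U$. For given $\mu(l)$, the cosets $l$ which satisfy it form a variety of finite type, which is a point if $\mu(l)=0$ \cite[\S1]{BFGM}. Write $\bar\mu(l)$ for the image in $\Lam$. Then $\val x=\lam-\bar\mu(l)$ must lie in $\cC$, so only finitely many values of $\mu(l)$ occur. For each $l$, the possible $u$ form the fiber of $\cY^{\val x}$ over $(\val x)\cdot0$, up to conjugation by $A(\cO)$.

It follows that $\overline\cY{}^\lam$ lies in a part of finite type of the Beilinson--Drinfeld Grassmannian of the reductive group $G\times A$. Being closed there, it is proper over $\cA^\lam$.

{\it The normalizing factor.} We compute the power of $q$ in \eqref{E:model} at the arc $(x,Ul)$. The infinitesimal action is
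$$\fg\oplus\fa\ni(\xi,\zeta)\mapsto\big(x\xi,\ Ul\cdot(\xi-\zeta')\big),\qquad\zeta'=\Ad(l^{-1})\zeta\in\fl(F).$$
The substitution $\xi=\xi'+\zeta'$ has determinant $1$ and makes this map block triangular. One block is the action of $\fg/\fu$ at $Ul$, on which the volume form of $Y$ is a unit. The other block is
$$\fu\oplus\fa\ni(\xi',\zeta)\mapsto x(\xi'+\zeta').$$
The group $L$ acts on $X^\circ/U$ through $A$, so $x\zeta'\equiv x\zeta$ modulo $x\fu(F)$. This block therefore has the same determinant as the action of $\Lie R$. So the local factor in \eqref{E:model} is
$$q^{-\la\kappa,\val x\ra/2}\,\Phi_X(x)\,\Phi_Y(Ul).$$

{\it Conclusion.} Sum this over $u$ and $l$. We see that $\pi_!\ic_{\overline\cY{}^\lam}$ is the Euler product of the series
$$\Rad(\Phi_X)\cdot\sum_{l}\Phi_Y(Ul)\,e^{\bar\mu(l)}.$$
Since $\pi$ is proper, Lemma \ref{L:Euler} shows that the $\Log$ of this series is self-dual. By Lemma \ref{L:As}(2), this $\Log$ equals $\Log\As(\Phi_X)+\bar b$, where
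$$b=\bd^\dagger-\bd+\Log\sum_l\Phi_Y(Ul)\,e^{\mu(l)}$$
is a series on the cocharacter lattice of $L/[L,L]$, and $\bar b$ is its image on $\Lam$.

The series $b$ depends on $P$ but not on $X$. The variety $X_P$ satisfies (H1) and (H2), and its parabolic subgroup is $P$. Applying what we have proved to $X_P$ and using \eqref{E:BFGM}, we find that $\bd+b$ is self-dual. The theorem follows by subtraction.
\end{proof}

\section{Proof of Theorem \ref{T:L} and Theorem \ref{T:main}}\label{S:proof}

Put $\mathbf m=\Log\As(\Phi_X)$. We first make the functional equations explicit.

\begin{Prop}\label{P:red}
For every spherical root $\gam$,
\begin{equation}\label{E:red}
\red_\gam(\mathbf m-\bd)=-(1+q^{-1})e^{\alpha_\gam}+q^{-1/2}\sum_{D\in\cD(\gam)}e^{\nu_D}.
\end{equation}
\end{Prop}

\begin{proof}
The function $\Phi_X$ is a combination of the $\delta_\theta$ with $\theta\in\Lam^-$, and only finitely many of them contribute to a given coefficient of $\As(\Phi_X)$. So Proposition \ref{P:FE} gives
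\begin{equation}\label{E:redN}
\red_\gam\mathbf m=\red_\gam\Log\As(\delta_0)=-\Log N-e^{\gam^\vee}.
\end{equation}

Suppose first that $\gam$ is not of sphere type. Then $\alpha_\gam=\gam^\vee$. By \eqref{E:redd} and \eqref{E:redN},
$$\red_\gam(\mathbf m-\bd)=(-\Log N-x_1-x_2)-(1+q^{-1})e^{\gam^\vee}.$$
The left side is self-dual by Theorem \ref{T:dual}, and so is the last term. After a finite extension of $k$, the torsion-freeness hypothesis of Lemma \ref{L:quad} holds. That lemma gives $-\Log N=x_1+x_2$, which proves \eqref{E:red}.

Now let $\gam$ be of sphere type. By \eqref{E:redN} and Lemma \ref{L:As}(2), the left side of \eqref{E:red} is
\begin{equation}\label{E:redRad}
\red_\gam\big(\Log\Rad(\delta_0)-\bd^\dagger\big).
\end{equation}
We claim that \eqref{E:redRad} is the same for $X$ and for $X_\gam$. The part of $\bd$ which comes from $\fu_Q^\vee$ is $s_\gam$-invariant, so it can be dropped. Next, integration of $\delta_0$ along $U_Q(F)$ gives a non-negative $M(\cO)$-invariant function $\phi$ on $X_\gam(F)$ with the same series $\Rad$. It is supported on orbits of points $x_\theta$ with $\theta\in\cC$. By Proposition \ref{P:FE} and Lemma \ref{L:As}(2) for $X_\gam$, the series $\Rad(\phi)$ is an $s_\gam$-invariant multiple of the series $\Rad(\delta_0)$ of $X_\gam$. This proves the claim.

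So let $X=X_\gam$. The integral of $\delta_0(x_\lam u)$ over $U(F)$ is proportional to $q^{\la\kappa,\lam\ra}$ times the volume of the set of $g\in M(\cO)$ with $\val(x_0g)=\lam$. By Lemma \ref{L:Cartan}(2), $\val(x_0g)$ is determined by the orders of contact with the colors. These depend only on the image of $g$ in the flag variety, and they are the same for $X_\gam$ and for the quadric \eqref{E:sphere}. The number $\la\kappa,\nu_D\ra$ is the order along $D$ of the determinant of the vector fields of $\Lie R$, and it equals $m$ for both. We may therefore compute on the quadric.

There the integral at $a=t^j$ counts the solutions $w\in(\cO/t^j)^m$ of $\mathsf q(w)=1$. For $j\geq1$ their number is $q^{(j-1)(m-1)}$ times the number of solutions over $k$. As $k$ is large, the latter is $q^{m-1}+q^{(m-1)/2}$ for odd $m$, and $q^{m-1}-q^{m/2-1}$ for even $m$. For $m=1$ the two solutions belong to different colors. Write $z$, or $z_1$ and $z_2$, for the monomials $e^{\nu_D}$. Summing the geometric series, we obtain
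$$\renewcommand{\arraystretch}{2.3}
\begin{array}{c|c|c}
 & \Rad(\delta_0) & \bd^\dagger\\ \hline
m=1 & \dfrac{1-q^{-1}z_1z_2}{(1-q^{-1/2}z_1)(1-q^{-1/2}z_2)} & z_1z_2\\
m>1\text{ odd} & \dfrac{1-q^{-1}z^2}{(1-q^{-1/2}z)(1-q^{m/2-1}z)} & q^{m/2-1}z+z^2\\
m\text{ even} & \dfrac{1-q^{-1}z}{1-q^{m/2-1}z} & q^{m/2-1}z+z
\end{array}$$
The last column expresses the fact that $\fu^\vee$ is the sum of two $\mathfrak{sl}_2$-modules, of dimensions $m-1$ and $1$. In each row, $\Log\Rad(\delta_0)-\bd^\dagger$ is the right side of \eqref{E:red}.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
Consider the series
$$\mathbf n=\mathbf m-\bd+(1+q^{-1})[\fn_X]-q^{-1/2}[E_{\rm col}^+].$$
It is self-dual by Theorem \ref{T:dual}. It is $W_X$-invariant by Proposition \ref{P:red} and Lemma \ref{L:E}(2). Its support lies in $\cC\setminus0$. Hence it has a unique expansion
$$\mathbf n=\sum_{\theta\in\Lam^-\setminus0}n_\theta[V_\theta],$$
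and the coefficients $n_\theta\in\cK$ are self-dual. Let $\epsilon_\theta$ be $q^{-1/2}$ for rigid $\theta$, and $0$ otherwise. We have to prove that $n_\theta=\epsilon_\theta$.

We argue by induction. Assume this holds for all $\theta'\neq\theta$ with $\theta-\theta'\in\cC$; there are finitely many such $\theta'$ in $\Lam^-$. We have
$$\As(\Phi_X)=\Delta\cdot\Exp(\mathbf v),\qquad\mathbf v=\big(\bd-q^{-1}[\fn_X]\big)+q^{-1/2}[E_{\rm col}^+]+\mathbf n.$$
Let us compute the coefficient of $e^\theta$ modulo terms of weight $\leq-2$.

The polynomial $\Delta$ has no non-zero antidominant exponent, so the constant term of $\Exp(\mathbf v)$ contributes nothing. Products of two or more monomials of $\mathbf v$ involve only exponents $\lam$ with $\theta-\lam\in\cC\setminus0$. By the induction hypothesis these monomials have weight $\leq-1$, so the products can be ignored.

There remains $\Delta\cdot\mathbf v$. The first summand of $\mathbf v$ has weights $\leq-2$. The second contributes nothing, by Lemma \ref{L:E}(3). The third contributes $n_\theta$, by the Weyl character formula.

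Comparing with Lemma \ref{L:rigid}(1), we see that all weights of $n_\theta-\epsilon_\theta$ are $\leq-2$. This element is self-dual, so it is zero. Thus $\As(\Phi_X)$ equals \eqref{E:main}, and the values of $\Phi_X$ are given by \eqref{E:exact}.\qed

\subsection{Proof of Theorem \ref{T:L}}
By \cite{KS} there is a homomorphism $G_X^\vee\times SL_2\to G^\vee$ which extends $A^\vee\to T^\vee$ and whose restriction to $SL_2$ is principal in $L^\vee$. For $n\geq1$, let $H_n$ be the multiplicity space of the $n$-dimensional $\mathfrak{sl}_2$-module in $\fg^\vee/\fg_X^\vee$. It is a representation of $G_X^\vee$ isomorphic to its dual, and its weights lie in $\pm\cC$. Let $H_n^+$ be the part with weights in $\cC\setminus0$. The corresponding part of $\fg^\vee$ is $\fu^\vee$, so
$$\bd-q^{-1}[\fn_X]=\sum_{n\geq1}q^{-(n+1)/2}[H_n^+].$$

Put $V_1^+=E^+$ and $V^+_{n+1}=H_n^+$. These spaces are finite-dimensional, by Lemma \ref{L:rigid}(2). Assertion (1) is Theorem \ref{T:main}. Assertion (2) holds with the representation $H_n$ in degree $n+1$. In degree $1$ it holds, by Lemma \ref{L:E}(1), with the representation
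$$E_{\rm col}\oplus\bigoplus_{\theta\in\Theta}(V_\theta\oplus V_\theta^*).$$
This completes the proof.\qed

\end{document}
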